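# Planarity and Connectivity in Transitive-Closure Logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schirrmacher, Siebertz and Vigny proved that planarity is not expressible in separator logic, a fragment of monadic transitive-closure logic. We prove that it is not expressible in full transitive-closure logic $\mathrm{TC}$, with arbitrary arity, parameters, nesting and negation. More generally, a proper minor-closed class of graphs is definable in $\mathrm{TC}$ if and only if it has bounded treewidth. The two disjoint paths problem is not expressible in $\mathrm{TC}$ even on cubic planar graphs, whereas all of disjoint-paths logic is expressible on graphs of bounded treewidth. Finally, $k$-connectivity is expressible with operators of arity $i$ and with $j$ parameters if and only if $k\le i+j$. The case $k=2$, $i=1$, $j=0$ proves a conjecture of the same authors.

## 1 Introduction

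Transitive-closure logic $\mathrm{TC}$ extends first-order logic ($\mathrm{FO}$) by reachability along definable relations on tuples. On ordered structures it captures nondeterministic logarithmic space [11]. Without an order it is weaker: for example, it cannot express tree isomorphism [7]. Planarity is a natural test of its power on unordered graphs, since it is decidable in logarithmic space [1, 15] and definable in the stronger fixed-point logic [10].

Schirrmacher, Siebertz and Vigny [22] studied two extensions of $\mathrm{FO}$ by connectivity predicates. *Separator logic* $\mathrm{FO{+}conn}$, introduced independently by Bojańczyk [3], tests connectivity after the deletion of a fixed number of vertices. *Disjoint-paths logic* $\mathrm{FO{+}DP}$ tests for disjoint paths between given pairs. They proved that planarity is expressible in the second logic but not in the first, and that $k$ deletions do not suffice to express $(k+2)$-connectivity. They also compared separator logic with the fragments $\mathrm{TC}^i_j$, whose operators have arity $i$ and at most $j$ parameters. Separator logic with $k$ deletions is strictly contained in $\mathrm{TC}^1_k$, and they conjectured that $2$-connectivity is not expressible in $\mathrm{TC}^1_0$.

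Most later work concerns model checking for these logics and their extensions [13, 14, 20, 21]. The lower bound for planarity carries over to low rank MSO, which coincides with separator logic on weakly sparse classes [4]. An earlier, incomparable result excludes $\mathrm{FO}$ with modular counting, even on ordered graphs [12]. To our knowledge, the conjecture has remained open, and the inexpressibility of planarity was not known even for monadic transitive-closure logic.

In Section 3 we determine the minor-closed classes that are definable in $\mathrm{TC}$. They are exactly the classes of bounded treewidth and the class of all graphs (Theorem 3.15). In particular, planarity is not expressible at any arity. For the positive direction we choose disjoint paths that can be verified in a single sweep of bounded width. The rerouting argument is in the spirit of Robertson and Seymour's work on unique linkages [18] and uses Thomas's lean tree decompositions [23].

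For the negative direction we construct self-similar graphs on which a given $\mathrm{TC}$ formula collapses to a local one. They generalize the Tower of Hanoi graphs. Intuitively, a formula that moves a long distance through such a graph loses track of left and right. A related phenomenon is known from Rollik's planar traps for teams of finite automata [19], but here we must also handle nondeterminism, jumps and nested negation.

In Section 4 we apply the construction to the logics of [22]. The two disjoint paths problem is not expressible in $\mathrm{TC}$ (Theorem 4.1), and $k$-connectivity is expressible in $\mathrm{TC}^i_j$ exactly when $k\le i+j$ (Theorem 4.3). This proves the conjecture and shows that the parameter hierarchy is strict at every arity, complementing Grohe's arity hierarchy [9].

## 2 Preliminaries

**Graphs.** Unless stated otherwise, graphs are finite, simple, undirected and unordered. We write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $\mathrm{pw}$ for pathwidth. A *request* $M$ is a set of pairwise disjoint pairs $\{x,y\}$ of vertices, where $x=y$ is allowed. These vertices are its *terminals*. An *$M$-linkage* is a family of vertex-disjoint paths, one joining each pair.

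**Theorem 2.1** ([16, 17]). *Every minor-closed class is defined by finitely many excluded minors. If it has unbounded treewidth, then it contains all planar graphs.*

**Theorem 2.2** ([23], see also [2]). *Every graph has a tree decomposition of minimum width with the following property. If $A$ and $B$ are $b$-element subsets of the bags at nodes $s$ and $t$, then either there are $b$ disjoint $A$–$B$ paths, or two consecutive bags on the tree path from $s$ to $t$ share fewer than $b$ vertices.*

We also use that an automorphism of a tree fixes a vertex, inverts an edge, or translates a two-way infinite path [24].

**Logic.** The predicate $\mathrm{conn}_k(x,y,z_1,\dots,z_k)$ says that $x$ and $y$ are connected in $G-\{z_1,\dots,z_k\}$. The predicate $\text{disjoint-paths}_k[(x_1,y_1),\dots,(x_k,y_k)]$ says that the $k$ pairs are joined by internally vertex-disjoint paths. Adding these predicates to $\mathrm{FO}$ gives $\mathrm{FO{+}conn}$ and $\mathrm{FO{+}DP}$, respectively, and a subscript $k$ bounds their index. By [22], $k$-connectivity is expressible in $\mathrm{FO{+}conn}_{k-1}$, and containing a fixed minor is expressible in $\mathrm{FO{+}DP}$. Inclusions between logics refer to formulas, possibly with free variables.

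The *$r$-type* of a tuple is the isomorphism type of the substructure induced by the vertices within distance $r$ of it, with the tuple marked.

**Theorem 2.3** (Hanf locality [5, 8]). *For every degree bound and every $\mathrm{FO}$ formula $\varphi(\bar x)$ there are $r$ and $t$ such that the truth of $\varphi(\bar a)$ depends only on the $r$-type of $\bar a$ and on the number of vertices of each $r$-type, counted up to $t$.*

## 3 Transitive-closure logic

We write $R^*$ for the reflexive transitive closure of a relation $R$.

**Definition 3.1.** The logic $\mathrm{TC}$ extends $\mathrm{FO}$ by formulas $[\mathrm{TC}_{\bar x,\bar y}\,\varphi(\bar x,\bar y,\bar z)](\bar u,\bar v)$. Such a formula says that $(\bar u,\bar v)\in R^*$, where $R$ is defined by $\varphi$ for the given values of the *parameters* $\bar z$. Operators may be nested and negated. In $\mathrm{TC}^i_j$, every operator has $|\bar x|=|\bar y|=i$ and $|\bar z|\le j$.

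**Observation 3.2.** *We have $\mathrm{FO{+}conn}_k\subseteq\mathrm{TC}^1_k$ and $\mathrm{TC}^i_{j+1}\subseteq\mathrm{TC}^{i+1}_j$. Hence $\mathrm{TC}^i_j\subseteq\mathrm{TC}^{i+j}_0$, and every $\mathrm{TC}$ formula is equivalent to one in some $\mathrm{TC}^m_0$.*

The first inclusion is from [22]. For the second, store one parameter in an extra coordinate that no step changes.

### 3.1 Expressive power of transitive-closure logic

For a rooted forest $T$ on $V(G)$, let $T_v$ consist of $v$ and its descendants. We call $T$ a *$w$-forest* of $G$ if

- the sets $T_v$ for the roots $v$ are the components of $G$,
- the sets $T_c$ for the children $c$ of $v$ are the components of $G[T_v]-v$, and
- $|N(T_v)|\le w$ for all $v$.

Thus $T_v$ is connected and $N(T_v)$ consists of ancestors of $v$.

Every graph of treewidth at most $w$ has a $w$-forest. To build it, root a tree decomposition, and recursively choose as the root of each component $C$ a vertex of $C$ in the topmost bag meeting $C$. This bag contains $N(C)$, since each vertex of $N(C)$ was chosen earlier and shares a bag with a vertex of $C$.

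**Lemma 3.3.** *Let $G$ have treewidth at most $w$, and let $M$ be a request with at most $k$ pairs that has a linkage. Suppose that every leaf of some $w$-forest $T$ lies on every $M$-linkage. Then $\mathrm{pw}(G)$ is bounded by a function of $k$ and $w$.*

*Proof.* Call a vertex *essential* if it lies on every $M$-linkage.

**Claim 1.** *If a vertex set $C$ has no essential vertex and $|N(C)|\le a$, then $\mathrm{pw}(G[C])\le aw$.*

For $v\in C$, the connected set $T_v$ contains a leaf, so it meets $N(C)$. Order $C$ so that ancestors come first. The topmost vertices $v$ of any final segment have disjoint sets $T_v$, so there are at most $a$ of them. Every earlier vertex with a neighbor in the segment lies in one of their sets $N(T_v)$. Hence there are at most $aw$ such vertices, which proves the claim.

Add a clique on the terminals and apply Theorem 2.2. The bags have size at most $W=w+2k+1$. Root the decomposition at a bag containing all terminals. For a non-root node $t$, let $A_t$ be the intersection of its bag with its parent's bag, and let $V_t$ be the union of the bags in its subtree. All terminals in $V_t$ lie in $A_t$. Let $\mathcal P_t$ be the set of requests on $A_t$ that have a linkage in $G[V_t]$.

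Write $t\succeq t'$ if $t'$ is in the subtree of $t$ and $|A_t|=|A_{t'}|\le|A_s|$ for all nodes $s$ between them. In this case put $b=|A_t|$ and $J=G[V_t\setminus(V_{t'}\setminus A_{t'})]$. Theorem 2.2 gives $b$ disjoint $A_t$–$A_{t'}$ paths. Each meets $A_t$ and $A_{t'}$ exactly once, so it uses no added edge and lies in $J$.

Every family $\mathcal Q$ of $b$ such paths in $J$ gives an injection $\mathcal P_{t'}\to\mathcal P_t$. Namely, extend the nontrivial paths of a linkage along $\mathcal Q$, and move each one-vertex path to the other end of its path in $\mathcal Q$. Let $t^*$ be a deepest node with $t\succeq t^*$ and $|\mathcal P_{t^*}|=|\mathcal P_t|$.

**Claim 2.** *For $t'=t^*$ we have $\mathrm{pw}(J)\le 2b(w+1)$.*

For every $\mathcal Q$, the injection is now a bijection. So the part of an $M$-linkage inside $G[V_t]$ can be rerouted through $\mathcal Q$ and $G[V_{t^*}]$. Therefore every essential vertex of $J$ lies on every $\mathcal Q$.

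Call a separation $(L,R)$ of $J$ a *cut* if it has order $b$, $A_t\subseteq L$ and $A_{t^*}\subseteq R$. By submodularity, the cuts form a lattice. Take a maximal chain of cuts $(L_i,R_i)$ from $(A_t,V(J))$ to $(V(J),A_{t^*})$, and put

$$S_i=L_i\cap R_i,\qquad C_i=(L_{i+1}\cap R_i)\setminus(S_i\cup S_{i+1}).$$

Suppose that $x\in C_i$ is essential. By Menger's theorem, $x\in L\cap R$ for some cut $(L,R)$. Then the cut $((L\cup L_i)\cap L_{i+1},\,(R\cap R_i)\cup R_{i+1})$ has $x$ in its separator and refines the chain, a contradiction.

Since $N(C_i)\subseteq S_i\cup S_{i+1}$, Claim 1 gives $\mathrm{pw}(G[C_i])\le 2bw$. Add $S_i\cup S_{i+1}$ to the bags of these decompositions and concatenate them. This proves the claim.

Deleting the bag of $t^*$ shows that

$$\mathrm{pw}(G[V_t])\le W+\max\bigl(\{2W(w+1)\}\cup\{\mathrm{pw}(G[V_s]) : s\text{ a child of }t^*\}\bigr).$$

It remains to bound the depth of this recursion, as the root bag adds only $W$ more. Consider nodes $u_i=t_i^*$, where $t_{i+1}$ is a child of $u_i$, and let $b_i=|A_{u_i}|$. Suppose that $i<j$ and $b_i=b_j\le b_l$ for all $i<l<j$. Then $t_i\succeq u_i\succeq u_j$, so $|\mathcal P_{u_j}|<|\mathcal P_{u_i}|$ by the choice of $u_i$.

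Thus the minimum of any interval of the sequence $(b_i)$ occurs in it at most $p$ times, where $p$ is the number of requests on $W$ elements. By induction on the number of distinct values, the sequence has length less than $(p+1)^{W+1}$. ∎

**Theorem 3.4.** *For every $w$, every $\mathrm{FO{+}DP}$ formula is equivalent to a $\mathrm{TC}$ formula on the graphs of treewidth at most $w$.*

*Proof.* It suffices to express that a request $M$ with at most $k$ pairs has a linkage. Indeed, for internally disjoint paths we join equal or adjacent endpoints directly. For the other pairs we guess the first and last inner vertices, and we relativize to the graph without all original endpoints.

Fix a number $h$, to be chosen below. A *configuration* $(S,M')$ consists of a set of at most $h$ vertices and a request with at most $h$ pairs. Its *region* is the union of the components of $G-S$ that contain terminals of $M'$. We allow two kinds of steps.

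1. Replace two pairs $\{x,y\}$ and $\{x',y'\}$ by $\{x,y'\}$, if $yx'$ is an edge.
2. Pass to $(S',M'\cup\{\{x,y\}\})$, if there is a set $X\ni x,y$ such that $X$, $S'$ and the current region are pairwise disjoint. Here $X$ must be a single vertex or a component of $G-S''$ for some $S''$ of size at most $h$.

Configurations can be encoded by tuples of fixed length (one-vertex graphs being trivial), and the steps are definable in $\mathrm{FO{+}conn}$. So $\mathrm{TC}$ can say that some $(S,M)$ is reachable from $(\emptyset,\emptyset)$. Both steps preserve the property that $G-S$ has an $M'$-linkage. Hence this formula implies that $M$ has a linkage.

Conversely, suppose that $M$ has a linkage. We may ignore components without terminals. Fix a $w$-forest $T$. For an ancestor-closed set $Y$ containing the terminals, let $G_Y$ be obtained by contracting every vertex outside $Y$ into its nearest ancestor in $Y$. Then $G_Y$ is a minor of $G$ with $w$-forest $T[Y]$.

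Choose $Y$ minimal such that $G_Y$ has an $M$-linkage. A leaf of $T[Y]$ avoided by some linkage could be contracted into its parent. So Lemma 3.3 bounds $\mathrm{pw}(G_Y)$.

In a path decomposition of $G_Y$, add to each bag, for each of its original vertices $v$, the at most $w$ ancestors adjacent to $v$ in $G_Y$. The result is a path decomposition $S_1,S_2,\dots$ with bags of size at most some $h_0=h_0(k,w)$. Each component $C$ of $G-Y$ is a set $T_c$ contracted into the parent of $c$, so $N(C)$ lies in a bag.

Call the vertices of $Y$ and the components of $G-Y$ *units*. The linkage in $G_Y$ yields a linkage in the graph where each unit is contracted to a separate vertex. Expanding it gives an $M$-linkage $\mathcal L$ in $G$ that meets every unit in at most one subpath.

Assign each vertex of $Y$ to its last bag, and each component $C$ to a bag containing $N(C)$. Order the units by their bags, putting components first in case of a tie. Every component then precedes its neighbors. Consequently, if $P$ is the union of an initial segment, then $N(P)$ lies in the bag of its last unit.

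Let $M_P$ consist of the pairs of ends of the maximal subpaths of $\mathcal L$ in $P$. Then $|M_P|\le k+h_0$, and the region of $(N(P),M_P)$ is contained in $P$. Put $h=k+h_0+1$. Let $P'$ extend $P$ up to and including the next unit that meets $\mathcal L$. One step of the second kind and at most two of the first kind lead to $(N(P'),M_{P'})$. Starting with $P=\emptyset$, we thus reach some $(S,M)$. ∎

**Corollary 3.5.** *Every minor-closed class of bounded treewidth is definable in $\mathrm{TC}$.*

*Proof.* Let $w$ bound the treewidth. Let $\theta$ be the $\mathrm{FO{+}conn}$ sentence for the standard separator condition: for every set $X$ of at most $2w+3$ vertices there is a set $S$ of at most $w+1$ vertices such that each component of $G-S$ contains at most $w+1$ vertices of $X$.

Graphs of treewidth at most $w$ satisfy $\theta$. Conversely, $\theta$ implies treewidth at most $3w+3$. Indeed, given a connected set $C$ with $|N(C)|\le 2w+2$, apply $\theta$ to $X=N(C)\cup\{v\}$ with $v\in C$, and create the bag $X\cup(S\cap C)$. Each remaining component of $C$ has at most $2w+2$ neighbors, so we can recurse.

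The class is defined by $\theta$ together with sentences excluding finitely many minors. Translate the latter by Theorem 3.4 for treewidth $3w+3$. ∎

### 3.2 The limits of transitive-closure logic

Fix $m\ge1$ and a prime $\Delta>4m$.

**The graphs.** We define graphs $P_k$ with $\Delta$ distinguished vertices, called *ports* and indexed by $\mathbb Z_\Delta$. Fix $P_0$ to be either the cycle or the clique on $\mathbb Z_\Delta$. All its vertices are ports, and its edges have *level* $0$.

The graph $P_{k+1}$ is a ring of copies $P_k^a$ of $P_k$, for $a\in\mathbb Z_\Delta$. For every $a$ and $1\le s\le(\Delta-1)/2$, an edge of level $k+1$ joins port $s$ of $P_k^a$ to port $-s$ of $P_k^{a+1}$. Port $a$ of $P_{k+1}$ is port $0$ of $P_k^a$.

An *isomorphism* between copies of $P_k$ must preserve the levels and the set of ports. Three properties follow by induction on $k$.

- Every map $x\mapsto\pm x+a$ on the ports is induced by an automorphism. For rotations, shift the copies. For $x\mapsto-x$, send $P_k^a$ to $P_k^{-a}$ and reflect it.
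- Distinct ports of $P_k$ have distance at least $2^k$, since a path between them crosses both its first and its last copy.
- If $P_0$ is the cycle, then $P_k$ can be drawn in a disc with the ports on the boundary in cyclic order.

**Definition 3.6.** Let $A$ be a loopless, $\Delta$-regular, $m$-edge-connected multigraph. Replace each vertex by a copy of $P_n$, attach its $\Delta$ edges to distinct ports in any way, and give these edges level $n+1$. The resulting graph $A[n]$ is *admissible of depth $n$*. A statement holds *eventually* if it holds for all admissible graphs of sufficiently large depth.

Constants and bounds below never depend on the admissible graph $G$. A relation is *definable* if it is given by one $\mathrm{FO}$ formula using $E$ and predicates $E_0,E_1,\dots$ for the levels. Our aim is to show that every $\mathrm{TC}^m_0$ formula is eventually equivalent to such a formula.

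For $k\le n$, the copies of $P_k$ in the construction of $G$ are its *$k$-patches*, and the edges of level greater than $k$ are its *$k$-links*. The $k$-links form a perfect matching on the ports of the $k$-patches. The distance bound for ports gives:

$$\text{a connected subgraph with at most $2^k$ vertices contains at most one $k$-link.}\tag{1}$$

**Frames.** Fix $k<n$. Contracting the $k$-patches of $G$ gives a loopless $\Delta$-regular multigraph $\Gamma$. Let $F$ be an infinite graph made of copies of $P_k$ (*patches*) and a perfect matching on their ports (*links*), such that contracting the patches gives the $\Delta$-regular tree. Distances between patches are measured in $\Gamma$ or in this tree.

Let $U$ be the group of automorphisms of $F$ that preserve levels and links. Fix a patch $O$ of $F$, and let $|u|$ be the distance from $O$ to $uO$. A *frame* is a map $\pi\colon F\to G$ that sends each patch isomorphically onto a $k$-patch and sends links to $k$-links. Its *position* is the vertex $\pi(O)$ of $\Gamma$. Frames are covering maps, so walks lift along them.

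**Lemma 3.7.**

1. *A map that satisfies the frame conditions on a connected union of patches extends to a frame. An isomorphism between two patches of $F$ extends to an element of $U$.*
2. *If $\pi,\pi'$ are frames and $\pi(z)=\pi'(y)$, then $\pi'=\pi u$ for some $u\in U$ with $uy=z$.*
3. *If $2s+2\le2^k$, then a frame maps the ball of radius $s$ around each vertex isomorphically onto the ball around its image, with respect to $E,E_0,\dots,E_k$.*

*Proof.* For the first statement, extend outwards one patch at a time, using that the automorphisms of $P_k$ are transitive on the ports.

For the second, the equation $\pi u=\pi'$ determines $u$ on the patch of $y$, and then successively across every link. The induced map on the tree is locally bijective, hence bijective.

For the third, note that a frame is injective on any two linked patches. By (1), which also holds in $F$, distinct vertices at distance at most $2s+1$ have distinct images. For a covering map this implies the statement. ∎

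**Lemma 3.8.** *For every definable relation there are $r$ and $k$ such that, eventually, membership of a tuple depends only on its $r$-type with respect to $E,E_0,\dots,E_k$, and not on $G$.*

*Proof.* Take $r$ from Theorem 2.3. Choose $k$ above all levels in the formula, with $2^k\ge2r+2$. By Lemma 3.7, the $r$-types of vertices that occur in any one $k$-patch of $G$ are exactly those that occur in $O$. Eventually each of them occurs more often than the threshold of Theorem 2.3. ∎

We next prove three lemmas about moving frames. The first says that fewer than $m$ obstacles can be bypassed.

**Lemma 3.9.** *For all $k$ and $D$ there is $D'\ge D$ such that the following holds eventually. If $Z\subseteq V(\Gamma)$ and $|Z|<m$, then any two vertices at distance greater than $D'$ from $Z$ are joined by a path at distance greater than $D$ from $Z$.*

*Proof.* By (1), there is $k'\ge k$ such that every ball of radius $D$ in $\Gamma$ meets at most two $k'$-patches. Call a $k'$-patch *bad* if it meets such a ball around a vertex of $Z$. Delete the at most $2m-2$ bad patches from $G$.

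We show by induction on $j$ that if a $(k'+j)$-patch contains $s<2^j$ bad patches, then what remains of it has a component containing all but at most $s$ of its ports. This *main component* is unique, as $\Delta>2s$.

The case $j=0$ is trivial. For $j>0$, at most one copy in the ring contains $2^{j-1}$ or more bad patches, and all others have main components. Two consecutive such copies are joined by $(\Delta-1)/2\ge2m$ disjoint edges, of which at most $s$ have an end outside the main components. Hence all these main components lie in one component. It contains port $a$ whenever copy $a$ has no bad patch, which completes the induction.

Choose $j$ with $2^j>2m-2$, and call a $(k'+j)$-patch *clean* if it contains no bad patch. By the argument above, the main component of each $n$-patch contains all its clean patches. Choose $D'\ge D$ so that every $k$-patch at distance greater than $D'$ from $Z$ lies in a clean patch.

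For large $n$, by (1), each vertex of $Z$ is within distance $D'$ of at most one edge of $A$. So all but at most $m-1$ edges of $A$ join main components. Since $A$ is $m$-edge-connected, all clean patches lie in one component. ∎

The second lemma will let us undo a move by repeating it.

**Lemma 3.10.** *For every $g\in U$ and finite $B\subseteq V(F)$ there is $b$ with the following property. For every frame $\pi$ there are a frame $\psi$ and $\lambda\ge1$ such that $\psi g^t$ agrees with $\pi$ on $B$ whenever $\lambda$ divides $t$, and all $\psi g^t$ have positions within distance $b$ of $\pi(O)$.*

*Proof.* If $g$ fixes a vertex or inverts an edge of the tree, then all its orbits on $F$ are finite, and we take $\psi=\pi$.

Otherwise there is a path of patches $(X_t)_{t\in\mathbb Z}$ with $gX_t=X_{t+\ell}$ for some $\ell\ge1$. Let $y_t$ and $z_t$ be the ports of $X_t$ linked to $X_{t-1}$ and $X_{t+1}$. Let $F_t$ be the component of $F$ containing $X_t$ after the links of this path are deleted. Shift the indices so that $B\cup O\subseteq F_1\cup\dots\cup F_s$ for some $s$.

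A *$t$-passage* is the image $(y,z)$ of $(y_t,z_t)$ under an isomorphism from $X_t$ onto a $k$-patch of $G$. This notion depends only on $t$ modulo $\ell$. By the symmetries of $P_k$, the $t$-passages in a given patch are the pairs of ports with $z-y\in\Sigma$, for some nonempty $\Sigma=-\Sigma\subseteq\mathbb Z_\Delta\setminus\{0\}$.

Let $Q$ be the union of the $(k+1)$-patches that contain a $k$-patch equal or adjacent to one of $\pi(X_1),\dots,\pi(X_s)$. It has bounded diameter. Call a port of a $k$-patch in $Q$ *inner* if its link stays in $Q$. Each such patch has at most one port that is not inner. We weight the $t$-passages in each patch of $Q$ as follows.

- If all ports are inner, every $t$-passage has weight $1/|\Sigma|$.
- If port $a$ is not inner, choose $d\in\Sigma$. The inner ports are $a+d,a+2d,\dots,a+(\Delta-1)d$. Split this list into consecutive pairs, and give weight $1$ to both passages within each pair and weight $0$ to all others.

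In both cases, the $t$-passages starting at an inner port have total weight $1$, as do those ending there.

Form a digraph on the pairs $(t,y)$ with $t\in\mathbb Z_\ell$ and $y$ inner. A $t$-passage $(y,z)$ of positive weight gives an arc from $(t,y)$ to $(t+1,z')$, where $z'$ is linked to $z$. The weights form a circulation, so every arc lies on a directed cycle. The passages $(\pi y_t,\pi z_t)$, $1\le t\le s$, form a walk in this digraph. It therefore extends to a closed walk, of some length $\lambda\ell$.

Let $\psi=\pi$ on $F_1\cup\dots\cup F_s$. For $s<t\le\lambda\ell$, define $\psi$ on $F_t$ by extending an isomorphism that realizes the $t$-th passage. Extend periodically by $\psi g^\lambda=\psi$. The result is a frame that maps every $X_t$ into $Q$. All patches $g^tO$ have the same distance from the path $(X_t)$, which gives the bound $b$. ∎

The third lemma is a version of a result of Caprace and De Medts on open subgroups of groups acting on trees with primitive local action [6]. We include a direct proof.

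**Lemma 3.11.** *Let $B$ be the union of the patches within distance $\rho$ of $O$, and let $U_0\le U$ be its pointwise stabilizer. If a subgroup $H\le U$ contains $U_0$ and $gU_0g^{-1}$ for some $g$ with $|g|\ge2\rho+3$, then it contains every $u\in U$ with $|u|$ even.*

*Proof.* There are three consecutive links $e_1,e_2,e_3$, each separating $B$ from $gB$. An element of $U$ that fixes the ends of $e_i$ is the product of one that is the identity on one side of $e_i$ and one that is the identity on the other side. So it belongs to $H$.

Let $X$ be the patch between $e_1$ and $e_2$. On its ports, elements of $H$ induce the reflections about two distinct ports. Their product is a nontrivial rotation, which is transitive because $\Delta$ is prime. Since $H$ also contains the whole stabilizer of one port, it contains the setwise stabilizer of $X$. The same holds for the patch between $e_2$ and $e_3$.

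By conjugation and induction on distance, $H$ contains the stabilizer of every patch. Hence it is transitive on the patches at even distance from $O$. As it contains the stabilizer of $O$, the lemma follows. ∎

**Eliminating transitive closures.** Let $C(c,\rho,D)$ be the set of $m$-tuples whose coordinates can be split into $c$ nonempty *clusters*, each of diameter at most $\rho$ in $G$, at pairwise distance greater than $D$.

**Lemma 3.12.** *Let $R$ be a definable binary relation on $m$-tuples, let $1\le c\le m$, and let $\rho\ge0$. There are $D$ and a definable relation $S$ such that, eventually,*

$$\bigl(R\cap C(c,\rho,D)^2\bigr)^*\subseteq S\subseteq R^*.$$

*Proof.* By Lemma 3.8, $R$ is eventually given by a set $\Theta$ of $r$-types. Increase $k$ so that Lemma 3.7(3) applies with $s=2\rho+3r+1$. Let $B$ and $U_0$ be as in Lemma 3.11. We first describe $R$ by a finite automaton that moves $c$ frames.

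A *state* $q$ is an ordered partition of the $m$ coordinates into $c$ nonempty parts, together with tuples $\bar x_1,\dots,\bar x_c$ in $F$ indexed by these parts. Each $\bar x_i$ must meet $O$ and have diameter at most $\rho$, so it lies in $B$. There are finitely many states.

For frames $\pi=(\pi_1,\dots,\pi_c)$, let $\pi(q)$ be the $m$-tuple with clusters $\pi_i(\bar x_i)$. By Lemma 3.7, every tuple in $C(c,\rho,D)$, with its clusters, has this form. Each cluster determines the position of its frame. Call $\pi$ *$d$-spread* if its positions have pairwise distance greater than $d$.

Let $q'$ be a state with tuples $\bar x'_j$. A *transition* from $q$ to $q'$ consists of a partial injection $\sigma$ on $\{1,\dots,c\}$ and elements $u_i\in U$, for $i\in\operatorname{dom}\sigma$, such that:

- $\bar x_i$ and $u_i\bar x'_{\sigma(i)}$ have distance at most $2r+1$;
- the disjoint union of the $r$-neighborhoods of these matched pairs, of the unmatched $\bar x_i$ and of the unmatched $\bar x'_j$ has a type in $\Theta$.

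Tuples of frames $\pi,\pi'$ *follow* the transition if $\pi'_{\sigma(i)}=\pi_iu_i$ for all $i\in\operatorname{dom}\sigma$. The following hold eventually.

**(a)** If $\pi,\pi'$ follow a transition, and any two of the $2c$ clusters that are not matched to each other have distance greater than $2r+1$, then $\pi(q)\mathrel R\pi'(q')$.

**(b)** If $\pi(q)\mathrel R\pi'(q')$, and within each tuple the clusters have pairwise distance greater than $\rho+4r+2$, then $\pi,\pi'$ follow a transition.

Statement (a) is immediate from Lemma 3.7(3). For (b), match the clusters at distance at most $2r+1$; this is a partial injection. For each matched pair, lift a shortest connecting path along $\pi_i$ and obtain $u_i$ from Lemma 3.7(2). The type is in $\Theta$ by Lemma 3.7(3).

A *loop* at $q$ is a nonempty sequence $\alpha$ of consecutive transitions from $q$ back to $q$. Composition gives a partial injection $\sigma_\alpha$ and products $u_{\alpha,i}\in U$, for $i\in\operatorname{dom}\sigma_\alpha$.

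Fix a state $q$ that has a loop, and let $I$ be the intersection of the domains of all $\sigma_\alpha$. Every $\sigma_\alpha$ permutes $I$, for otherwise we could append a loop that removes an element of $I$ from the domain. In the same way, appending loops removes every index outside $I$ from the domain. Taking a power then gives a loop with $\sigma_\alpha=\mathrm{id}_I$. Thus

$$\mathcal M=\{(u_{\alpha,i})_{i\in I}:\sigma_\alpha=\mathrm{id}_I\}$$

is a nonempty subsemigroup of $U^I$.

Call $g\in U^I$ *executable* if there is $d$ such that, eventually, $\pi(q)\mathrel{R^*}\pi'(q)$ for all $d$-spread $\pi,\pi'$ with $\pi'_i=\pi_ig_i$ for $i\in I$. No relation between $\pi_i$ and $\pi'_i$ is required for $i\notin I$.

**Claim 1.** *The executable elements form a group $\mathcal H$ that contains $\mathcal M$ and $U_0^I$.*

A fixed $g$ moves positions by a bounded distance, so $\mathcal H$ is closed under products. If $g$ is executable, then so is every element of $gU_0^I$, with the same constants, since $U_0$ changes neither clusters nor positions.

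Let $g,h\in\mathcal M$ come from loops $\alpha,\beta$. We show that $gh\in\mathcal H$. Let $\pi,\pi'$ be sufficiently spread, with $\pi'_i=\pi_ig_ih_i$ for $i\in I$. The partial injections along $\alpha\beta$ link the pairs (time, index) into maximal chains, which we call *threads*. Choosing one frame on a thread determines all its frames, and their positions stay within a bounded distance of each other.

Use $\pi$ for the threads that meet the start and $\pi'$ for those that meet the end. This is consistent, because exactly the threads starting in $I$ meet both. Place all other threads far from these and from each other. This is eventually possible, as $\Gamma$ has bounded degree and grows with $n$.

A thread that meets only the start ends before the time between $\alpha$ and $\beta$, and a thread that meets only the end begins after that time. Hence any two threads involved in a common transition are far apart. By (a), we obtain an $R$-path from $\pi(q)$ to $\pi'(q)$.

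Next let $g\in\mathcal H$, and let $\pi,\pi'$ be sufficiently spread, with $\pi'_i=\pi_ig_i^{-1}$ for $i\in I$. For each $i\in I$, apply Lemma 3.10 to $g_i$, $B\cup g_i^{-1}B$ and $\pi_i$. This gives frames $\psi_i$ with a common period $\lambda\ge2$. On $B$, the frame $\psi_i$ agrees with $\pi_i$, and $\psi_ig_i^{\lambda-1}$ agrees with $\pi'_i$.

Starting from the $\psi_i$, execute $g$ exactly $\lambda-1$ times. Outside $I$, keep $\pi_i$ until the last execution and then switch to $\pi'_i$. The bound $b$ of Lemma 3.10 keeps all intermediate tuples sufficiently spread. So $g^{-1}\in\mathcal H$.

Hence $\mathcal H$ is a group containing $U_0^I$. For $g\in\mathcal M$ it contains $g^2$ and $g^3$, and therefore $g$. This proves the claim.

Call an index $i$ *anchored* at $q$ if $i\in I$ and $|g_i|$ is bounded over $g\in\mathcal H$.

**Claim 2.** *There is $d_q$ such that, eventually, $\pi(q)\mathrel{R^*}\pi'(q)$ whenever $\pi,\pi'$ are $d_q$-spread and $\pi_i(\bar x_i)=\pi'_i(\bar x_i)$ for all anchored $i$.*

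First let $\pi,\pi'$ differ in only one index $i$, which is not anchored, and let the two positions be equal or adjacent. If $i\notin I$, use that the identity is executable.

If $i\in I$, let $H$ be the group of all $u$ such that $(1,\dots,1,u,1,\dots,1)\in\mathcal H$, with $u$ in coordinate $i$. It contains $g_iU_0g_i^{-1}$ for all $g\in\mathcal H$. By Lemma 3.11, it contains every $u$ with $|u|$ even.

Every vertex of $\Gamma$ lies on a ring of odd length $\Delta$. So the two positions are joined by a walk of even length at most $\Delta+1$. Lifting it and applying Lemma 3.7(2) gives $\pi'_i=\pi_iu$ with $u\in H$ and $|u|\le\Delta+1$. These elements $u$ form finitely many cosets $uU_0$, so one spread constant works for all of them.

Now apply Lemma 3.9, with $Z$ the set of positions of the other $c-1<m$ frames. It gives a constant $d_q$ such that we can change any one unanchored frame arbitrarily, provided that the old and new tuples are $d_q$-spread.

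In the general case we may assume that $\pi_i=\pi'_i$ for anchored $i$. Move the other frames, one at a time, to positions far from each other and from all positions of $\pi$ and $\pi'$. Then move them, one at a time, to their targets. This proves the claim.

Let $Q_q$ be the set of pairs $(\pi(q),\pi'(q))$ in Claim 2, and let $Q_q=\emptyset$ if $q$ has no loop. This relation is definable. By Lemma 3.7(1), it suffices to quantify over the images of the finite set $B$. Patches, ports and bounded distances in $\Gamma$ are definable from $E,E_0,\dots,E_k$.

Choose $D\ge\rho+4r+2$ so large that frames whose clusters have pairwise distance greater than $D$ are $d_q$-spread for every $q$. Consider an $R$-path in $C(c,\rho,D)$, and choose a state and frames for each of its tuples. By (b), consecutive frames follow transitions. The *record* of a tuple consists of its state and its anchored clusters. We show that the path has a bounded number of distinct records.

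A state without a loop occurs at most once. For any other state $q$, let $\alpha$ be the loop from its first occurrence to a later one. For each possible value of $\sigma_\alpha$, fix in advance a loop $\beta$ with $\sigma_{\beta\alpha}=\mathrm{id}_I$. One such loop is a loop inducing $\mathrm{id}_I$, followed by a suitable power of a fixed loop inducing $\sigma_\alpha$.

If $j=\sigma_\alpha(i)$ is anchored, then $u_{\beta,j}u_{\alpha,i}$ is the $j$-th coordinate of an element of $\mathcal M\subseteq\mathcal H$. So $|u_{\alpha,i}|$ is bounded. Therefore the anchored clusters at every occurrence of $q$ lie within a bounded distance of the tuple at its first occurrence. As degrees are bounded, the number of records is at most a constant $L$.

We now shorten the path. From the current tuple, go to the last tuple with the same record by at most one $Q_q$-step, then take one $R$-step, and repeat. This takes at most $2L$ steps. So $S=(\mathrm{id}\cup R\cup\bigcup_qQ_q)^{2L}$ is as required, where the power denotes composition. ∎

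**Theorem 3.13.** *Every $\mathrm{TC}^m_0$ formula is eventually equivalent to an $\mathrm{FO}$ formula with level predicates. In particular, every $\mathrm{TC}^m_0$ sentence has the same truth value in all admissible graphs of sufficiently large depth.*

*Proof.* By induction on formulas and Lemma 3.8, it suffices to show that $R^*$ eventually equals a definable relation whenever $R$ is a definable binary relation on $m$-tuples. We argue as in state elimination for finite automata.

Let $T(c,\rho)$ be the set of $m$-tuples that split into at most $c$ clusters of diameter at most $\rho$. We prove the assertion for all $\rho$ and all definable $R\subseteq T(c,\rho)^2$, by induction on $c$. The case $c=0$ is trivial, and the case $c=m$ covers all relations.

For $c\ge1$, take $D$ and $S$ from Lemma 3.12. Let $Z=T(c,\rho)\setminus C(c,\rho,D)$. Merging two close clusters shows that $Z\subseteq T(c-1,2\rho+D)$. Define

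$$R_1=(\mathrm{id}\cup R)\circ S\circ(\mathrm{id}\cup R),\qquad R_2=R_1\cap Z^2 .$$

Eventually $R_1\subseteq R^*$, and $R_1$ contains the pair of ends of every $R$-path without inner tuples in $Z$. Cutting a path at its visits to $Z$ gives $R^*=R_1\circ R_2^*\circ R_1$. The induction hypothesis applies to $R_2$. ∎

Let $A_\Delta$ be the multigraph with two vertices and $\Delta$ parallel edges. In $A_\Delta[n]$ we join port $a$ of one copy of $P_n$ to port $-a$ of the other.

**Theorem 3.14.** *Planarity is not expressible in $\mathrm{TC}$. More precisely, if a $\mathrm{TC}$ sentence holds in all cubic planar graphs, then for every $t$ it holds in some cubic graph with a $K_t$ minor.*

*Proof.* We may assume that the sentence is in $\mathrm{TC}^m_0$. Choose a prime $\Delta>\max(4m,t)$ and let $P_0$ be the cycle. The graphs $A_\Delta[n]$ and $K_{\Delta+1}[n]$ are cubic and admissible. The first is planar, and the second has a $K_t$ minor. By Theorem 3.13, they agree on the sentence for large $n$. ∎

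**Theorem 3.15.** *A minor-closed class is definable in $\mathrm{TC}$ if and only if it has bounded treewidth or contains all graphs. In particular, containing a fixed graph $H$ as a minor is expressible in $\mathrm{TC}$ if and only if $H$ is planar.*

*Proof.* Corollary 3.5 gives one direction. By Theorem 2.1, every other minor-closed class contains all planar graphs and excludes some $K_t$, so Theorem 3.14 applies. The $H$-minor-free graphs have bounded treewidth exactly when $H$ is planar. ∎

## 4 Connection to other logics

### 4.1 Disjoint-paths logic

Planarity is expressible in $\mathrm{FO{+}DP}$, whereas bipartiteness is expressible in $\mathrm{TC}$ but not in $\mathrm{FO{+}DP}$ [22]. By Theorem 3.14, the two logics are incomparable. The predicate for one path is in $\mathrm{TC}^1_0$, and two paths already lead outside $\mathrm{TC}$.

**Theorem 4.1.** *The predicate $\text{disjoint-paths}_2$ is not expressible in $\mathrm{TC}$, even on cubic planar graphs.*

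*Proof.* Suppose that a $\mathrm{TC}^m_0$ formula expresses it. Choose a prime $\Delta>4m$ and let $P_0$ be the cycle. By Theorem 3.13 and Lemma 3.8, the truth of the formula eventually depends only on the $r$-type with levels up to $k$, for some $r$ and $k$. We may assume that $2^k\ge2r+4$.

In the plane graph $A_\Delta[n]$, take two consecutive edges $xx'$ and $yy'$ of level $n+1$, with $x$ and $y$ in the same copy of $P_n$. The pairs $(x,y)$ and $(x',y')$ have disjoint paths, one in each copy. The pairs $(x,y')$ and $(x',y)$ do not, since $x,x',y',y$ lie on a face in this cyclic order.

For large $n$, the two edges have distance greater than $2r+1$. Some element of $U$ exchanges the ends of any given link of $F$. By Lemma 3.7(3), the $r$-neighborhood of $\{y,y'\}$ therefore has an automorphism exchanging $y$ and $y'$. So $(x,y,x',y')$ and $(x,y',x',y)$ have the same $r$-type, a contradiction. ∎

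Together with Theorems 2.1 and 3.4, this gives the following.

**Corollary 4.2.** *For a minor-closed class $\mathscr C$, the following are equivalent:*

1. *$\mathscr C$ has bounded treewidth;*
2. *$\mathrm{FO{+}DP}\subseteq\mathrm{TC}$ on $\mathscr C$;*
3. *$\text{disjoint-paths}_2$ is expressible in $\mathrm{TC}$ on $\mathscr C$.*

### 4.2 Separator logic

**Theorem 4.3.** *For $i,k\ge1$ and $j\ge0$, $k$-connectivity is expressible in $\mathrm{TC}^i_j$ if and only if $k\le i+j$.*

*Proof.* If $k\le i+j$, then $\mathrm{FO{+}conn}_{k-1}\subseteq\mathrm{TC}^1_{i+j-1}\subseteq\mathrm{TC}^i_j$ by Observation 3.2.

Now let $k>m=i+j$. Choose a prime $\Delta>\max(4m,k)$ and let $P_0$ be the clique. We first show that $A_\Delta[n]$ is $(\Delta-1)$-connected. Delete at most $\Delta-2$ vertices. By induction on the level, every patch remains nonempty and connected, since disconnecting a ring requires destroying $\Delta-1$ disjoint edges. Also, one of the $\Delta$ edges between the two copies of $P_n$ survives.

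For the second graph, take two cycles of length $m+2$ and give each edge multiplicity $(\Delta-1)/2$. Add a matching of size $m$ between the cycles. In each cycle, add an edge between the two unmatched vertices. The resulting multigraph $A$ is $\Delta$-regular and $m$-edge-connected. Deleting the $m$ ends of the matching on one side disconnects $A[n]$.

Thus $A_\Delta[n]$ is $k$-connected and $A[n]$ is not. By Theorem 3.13, any sentence of $\mathrm{TC}^i_j\subseteq\mathrm{TC}^m_0$ has the same truth value in both for large $n$. ∎

**Corollary 4.4.** *$2$-connectivity is not expressible in $\mathrm{TC}^1_0$. For all $i\ge1$ and $j\ge0$ we have $\mathrm{TC}^i_j\subsetneq\mathrm{TC}^i_{j+1}$, and $\mathrm{FO{+}conn}_k\subseteq\mathrm{TC}^i_j$ if and only if $k<i+j$.*

## 5 Conclusion

Among proper minor-closed classes, bounded treewidth is the exact boundary both for definability in $\mathrm{TC}$ and for the expressibility of disjoint paths. For connectivity, the sum of the arity and the number of parameters is the exact resource needed.

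The lower bounds rest on the collapse of $\mathrm{TC}$ to local formulas on our graphs. With counting one can measure distances, so this collapse fails. We leave open whether planarity is expressible in transitive-closure logic with counting.
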